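\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\ti}[1]{\tilde{#1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}
\title[A SCHWARZ LEMMA FOR LINEAR SYSTEMS]{A SCHWARZ LEMMA FOR LINEAR SYSTEMS UNDER NONNEGATIVE RICCI CURVATURE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp Schwarz Lemma for linear systems of holomorphic functions on complete K\"ahler manifolds with nonnegative Ricci curvature, and on a larger class of almost-Hermitian manifolds. It says that at a generic point the total order of vanishing is at most the total order of growth. Consequently, in complex dimension $n$, the holomorphic functions of growth order at most $d$ form a space of dimension $O(d^n)$, with the Euclidean leading constant. As an application, every holomorphic map from such a K\"ahler manifold to a compact Hermitian manifold with negative holomorphic sectional curvature is constant.
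\end{abstract}

\maketitle

\section{Introduction}
By the classical Schwarz Lemma, a nonzero entire function that grows like $|z|^d$ cannot vanish anywhere to order greater than $d$. Yau \cite{Ya2} asked for the consequences of this principle on complete K\"ahler manifolds $M^n$ with nonnegative bisectional curvature. In particular he conjectured that the space $\cO_d(M)$ of holomorphic functions of growth order at most $d$ is never larger than $\cO_d(\C^n)$. Mok \cite{Mo} obtained the bound $Cd^n$ under further assumptions. The conjecture was proved by Ni \cite{Ni} for maximal volume growth and by Chen, Fu, Yin and Zhu \cite{CFYZ} in general, and Liu \cite{Liu} extended it to nonnegative holomorphic sectional curvature. All these proofs bound the vanishing order of a single function by its growth.

The Liouville part of Yau's Schwarz Lemma \cite{Ya1} needs only nonnegative \emph{Ricci} curvature on the domain, and Tosatti \cite{To} extended it to almost-Hermitian manifolds. Under this weaker hypothesis much less is known about functions that grow. Those of sublinear growth are constant \cite{CY}, and those of linear growth were studied by Li \cite{Li1}. For general $d$ the best bound we know of is $\dim\cO_d(M)\leq Cd^{2n-1}$. It is due to Colding--Minicozzi \cite{CM} and Li \cite{Li2}, and it counts all harmonic functions.

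There is a reason for the difficulty: the Schwarz Lemma for a single function is false. For $n\geq3$, Stenzel's complete Ricci-flat metric \cite{St} on the smooth affine quadric in $\C^{n+1}$ gives the coordinates growth order $n/(n-1)<2$. Yet at every point the equation of the tangent hyperplane vanishes to order $2$.

We show that the Schwarz Lemma does hold, in sharp form, once it is summed over a linear system. We work on a complete connected almost-Hermitian manifold $(M^{2n},J,g)$, with the curvature and the Laplacian $\Delta$ of its canonical connection (see Section 2). Let $\rho$ be the distance from a fixed point. We assume that
\begin{equation}\label{hyp}
\text{the second Ricci curvature is nonnegative, and }\ \Delta\rho^2\leq C_0
\end{equation}
in the sense of distributions, for some constant $C_0\geq0$. By the Laplacian comparison theorem, \emph{every complete K\"ahler manifold with nonnegative Ricci curvature satisfies \eqref{hyp}}.

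The \emph{degree} $\deg s$ of a holomorphic function $s$ is the infimum of the $d\geq0$ for which $s=O((1+\rho)^d)$, and we put $\cO_d(M)=\{s:\deg s\leq d\}$. If $V$ is a finite-dimensional space of holomorphic functions, its \emph{total order} $\ord_xV$ at $x$ is the largest value of $\sum_a\ord_xs_a$ over all bases $\{s_a\}$ of $V$. Finally, list the monomials in $n$ variables by increasing degree, and let $\sigma_n(D)$ be the sum of the degrees of the first $D$ of them.

\begin{theorem}\label{main1}
Let $(M^{2n},J,g)$ satisfy \eqref{hyp}. Let $s_1,\dots,s_D$ be linearly independent holomorphic functions of finite degree, with span $V$. Then for all $x$ in a dense open set,
$$\sigma_n(D)\leq\ord_xV\leq\sum_{a=1}^D\deg s_a.$$
\end{theorem}

For every $D$ both inequalities are equalities for the first $D$ monomials on $\C^n$. From this we get the Euclidean count of holomorphic functions.

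\begin{theorem}\label{main2}
Let $(M^{2n},J,g)$ satisfy \eqref{hyp}. Then for every $d\geq0$,
$$\dim\cO_d(M)\leq\binom{n+k}{n},\qquad k=\left\lceil\Big(1+\frac1n\Big)d\right\rceil.$$
Moreover the following limit exists, and
$$\lim_{d\to\infty}\frac{\dim\cO_d(M)}{\dim\cO_d(\C^n)}\leq1.$$
\end{theorem}

One cannot simply take $k=\lfloor d\rfloor$, since this fails for Stenzel's metric at $d=n/(n-1)$. We do not know whether $k=d$ is allowed for all integers $d$.

Theorem \ref{main1} also gives a Siegel theorem with a sharp B\'ezout bound. Write $\cO_P(M)=\bigcup_d\cO_d(M)$.

\begin{cor}\label{cor1}
Let $(M^{2n},J,g)$ satisfy \eqref{hyp}. Let $f_1,\dots,f_m\in\cO_P(M)$ have differentials that are independent at some point, with $m\leq n$ as large as possible. Then the field of fractions of $\cO_P(M)$ is a finite extension of $\C(f_1,\dots,f_m)$, of degree at most $\prod_i\deg f_i$.
\end{cor}

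As an application we return to the Liouville theorem for maps. Yau \cite{Ya1} assumed that the Hermitian target has negative bisectional curvature, and Royden \cite{Ro} showed that holomorphic sectional curvature suffices if the target is K\"ahler. For other Hermitian targets the Chern--Lu formula contains a term that the holomorphic sectional curvature does not control, and the known results impose further conditions \cite{YZ}, \cite{BS}. For compact targets we remove them.

\begin{theorem}\label{main3}
Let $M$ be a complete connected K\"ahler manifold with nonnegative Ricci curvature, and let $N$ be a compact Hermitian manifold whose Chern connection has negative holomorphic sectional curvature. Then every holomorphic map $f:M\to N$ is constant.
\end{theorem}

This theorem, and only this one, uses the recent work on Kobayashi's conjecture \cite{OAI}, \cite{LSWZ}, \cite{QT}, in the form stated in Section 6. That work already covers the case of compact $M$. We do not obtain a pointwise bound for $df$ when the Ricci curvature has a negative lower bound.\\

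The proof of Theorem \ref{main1} goes as follows. The Wronskian of $V$ is a holomorphic tensor, so by the Bochner formula it cannot decay. On the other hand each derivative that enters it should gain a factor $1/R$ on a ball of radius $R$. Cauchy estimates for higher derivatives would need the full curvature tensor. Instead we compare each derivative with the previous one by means of an osculating map, whose energy is again controlled by the Bochner formula.

Osculating maps and their Pl\"ucker formulas come from the Weyl--Ahlfors theory of holomorphic curves \cite{Ah}. The idea of doing Nevanlinna theory with a diffusion in place of spheres is due to Carne \cite{Ca} and Atsuji \cite{At}.

Section 2 contains the background on holomorphic tensors, and Section 3 a mean value inequality that takes the place of the maximum principle. Theorem \ref{main1} is proved in Section 4, Theorem \ref{main2} and Corollary \ref{cor1} in Section 5, and Theorem \ref{main3} in Section 6.

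\section{Almost-Hermitian manifolds and holomorphic tensors}
In this section we fix the notation and recall the Bochner formula. For details see \cite{To}, Sections 2, 3 and 5.\\

The canonical connection $\nabla=\nabla'+\nabla''$ of $(M,J,g)$ preserves $J$ and $g$, and its torsion has no $(1,1)$ part. For a K\"ahler metric it is the Levi-Civita connection. In a unitary frame $\{e_i\}$ of $T'M$, the second Ricci curvature is $R'_{k\ov{\ell}}=\sum_iR^\ell_{ki\ov{i}}$. We set
$$\Delta u=\sum_iu_{i\ov{i}},$$
which is one half of the canonical Laplacian of \cite{To}. It is the sum of one half of the Laplace--Beltrami operator and a vector field. Subharmonicity always refers to $\Delta$.

A map is holomorphic if its differential is complex linear. If $\phi$ is a holomorphic map to a complex manifold, then
\begin{equation}\label{chain}
\Delta(u\circ\phi)=\sum_i\del\ov{\del}u\,(\phi_*e_i,\ov{\phi_*e_i}).
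\end{equation}
If $z$ is a holomorphic function, then $\nabla''dz=0$. A section $\tau$ of a bundle obtained from $(T'M)^*$ by tensor and exterior products is called a \emph{holomorphic tensor} if $\nabla''\tau=0$.

\begin{lemma}\label{bochner}
If the second Ricci curvature is nonnegative and $\tau$ is a holomorphic tensor, then $\Delta\log|\tau|^2\geq0$ wherever $\tau\neq0$.
\end{lemma}
\begin{proof}
Since the torsion has no $(1,1)$ part, commuting $\nabla'$ and $\nabla''$ gives
$$\Delta|\tau|^2=|\nabla'\tau|^2+\langle R'\tau,\tau\rangle.$$
Here $R'$ acts on each index in turn, so the last term is nonnegative. We conclude using $|\del|\tau|^2|\leq|\tau||\nabla'\tau|$.
\end{proof}

We call $u\not\equiv-\infty$ \emph{almost subharmonic} if it is locally the sum of a subharmonic function and a smooth function.

\begin{lemma}\label{extend}
Let $u:M\to[-\infty,\infty)$ be continuous, and smooth on the nonempty set $U=\{u>-\infty\}$. Suppose that $\Delta u\geq a+b$ on $U$, where $a\geq0$ is continuous on $U$ and $b$ is smooth on $M$. Then $u$ is almost subharmonic, $U$ has full measure, and $\Delta u\geq a+b$ on $M$ as distributions.
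\end{lemma}
\begin{proof}
Solve $\Delta v=b$ locally. Then $u-v$ is subharmonic where it is finite, hence everywhere. As $M$ is connected, $u$ is locally integrable. The measure $\Delta u-b$ is nonnegative, and it dominates $a$ on $U$.
\end{proof}

We will use Hermitian line bundles $L$ on $M$ that are either trivial and flat, or equal to $f^*\cO(k)$, $k\geq1$, for a holomorphic map $f$ to a projective space, with the Fubini--Study metric and its connection. If $t$ is a local holomorphic frame, we put
$$e_L=-\Delta\log|t|^2\geq0.$$
By Lemma \ref{extend}, the zero set of a nonzero holomorphic section of $L$ has measure zero. In particular $\cO_P(M)$ is an integral domain.

\section{The mean value inequality}
In this section we construct probability measures on the balls $B_R=\{\rho<R\}$ that play the role of the uniform measure on a circle of radius $R$. They are the laws of the diffusion generated by $\Delta$, stopped at a rate that blows up at $\del B_R$.

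\begin{lemma}\label{mean}
Assume \eqref{hyp}, and let $o\in M$ and $R\geq1+2\rho(o)$. Then there are a function $G\geq0$ and an absolutely continuous probability measure $\mu$, both on $B_R$, with the following properties.
\begin{enumerate}
\item[(i)] If $u$ is almost subharmonic on $M$ and $\Delta u\geq a$, where the function $a$ is locally bounded below, then
$$u(o)+\int Ga\,dV\leq\int u\,d\mu.$$
\item[(ii)] For every measurable $a\geq0$,
$$\int\log a\,d\mu\leq\log\int Ga\,dV-2\log R+C_1,$$
where $C_1$ depends only on $C_0$.
\item[(iii)] $G$ is at most the minimal Green's function of $R^{-2}-\Delta$ on $M$ with pole $o$.
\end{enumerate}
\end{lemma}
\begin{proof}
On $B_R$ let
$$\psi=-\log\Big(1-\frac{\rho^2}{R^2}\Big),\qquad q=\frac{e^{2\psi}}{R^2}=\frac{R^2}{(R^2-\rho^2)^2}.$$
Then $\psi(o)\leq1$, and as distributions
$$\Delta\psi=\frac{\Delta\rho^2}{R^2-\rho^2}+\frac{|\del\rho^2|^2}{(R^2-\rho^2)^2}\leq(C_0+2)q.$$
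Exhaust $B_R$ by smooth domains $\Omega\Subset B_R$ containing $o$. Let $G_\Omega=G_\Omega(o,\cdot)$ and $\nu_\Omega$ be the Dirichlet Green's function and the harmonic measure at $o$ of the operator $q-\Delta$ on $\Omega$. For $u$ almost subharmonic near $\ov{\Omega}$, the Riesz representation formula reads
\begin{equation}\label{riesz}
u(o)=\int_{\del\Omega}u\,d\nu_\Omega+\int_\Omega G_\Omega\,(qu\,dV-\Delta u).
\end{equation}
Taking $u=1$ and then $u=-\psi$, we get
$$\nu_\Omega(\del\Omega)+\int qG_\Omega\,dV=1,\qquad\int\psi\,d\nu_\Omega+\int\psi\,qG_\Omega\,dV\leq C_0+3.$$
Since $\psi$ tends to infinity at $\del B_R$, the mass of $\nu_\Omega$ tends to $0$ as $\Omega$ increases to $B_R$. Let $G$ be the increasing limit of $G_\Omega$, and let $\mu=qG\,dV$. Then $\mu$ is a probability measure, and $\int\psi\,d\mu\leq C_0+3$.

In (i), $u$ is bounded above and $a/q$ is bounded below on $B_R$. So (i) follows from \eqref{riesz} by monotone convergence. For (ii), Jensen's inequality gives
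$$\int\log a\,d\mu\leq\log\int\frac aq\,d\mu+\int\log q\,d\mu\leq\log\int Ga\,dV-2\log R+2(C_0+3).$$
Finally (iii) follows from $q\geq R^{-2}$ and the maximum principle.
\end{proof}

The \emph{characteristic} of $L$ is
$$T_L(R)=\int Ge_L\,dV\geq0.$$

\section{The Schwarz Lemma}
In this section we prove Theorem \ref{main1}. We assume \eqref{hyp}, and we let $V$ be a space of holomorphic sections of $L$, of finite dimension $D\geq1$, with a Hermitian inner product.\\

Let $F^j_x\subset V$ consist of the sections that vanish to order at least $j$ at $x$. The codimension of $F^{j+1}_x$ is the rank of the $j$-jet map at $x$, so it is lower semicontinuous. Put $U_{-1}=M$. Inductively, let $D_j$ be the maximum of this codimension on $U_{j-1}$, and let $U_j\subset U_{j-1}$ be the open set where the maximum is attained. Thus $D_0=1$. We write $r_0=1$ and $r_j=D_j-D_{j-1}$.

On $U_1$ the map to $\mathbb{P}(V^*)$ defined by $V$ has constant complex rank $r_1$. So locally it is a holomorphic submersion onto a complex submanifold. Hence near any point of $U_1$ there are a holomorphic submersion $z=(z^1,\dots,z^{r_1})$ and a holomorphic frame $t$ of $L$ such that $s/t$ is a holomorphic function of $z$ for all $s\in V$. It follows that on $U_j$, for $j\geq1$, the spaces $F^1,\dots,F^{j+1}$ form subbundles that depend holomorphically on $z$. For $s\in F^j_x$ the leading term
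\begin{equation}\label{lead}
\ell_j(s)=(\nabla')^js(x)=\sum\frac{\del^j(s/t)}{\del z^{a_1}\cdots\del z^{a_j}}\,dz^{a_1}\otimes\dots\otimes dz^{a_j}\otimes t
\end{equation}
vanishes exactly when $s\in F^{j+1}_x$. Therefore
\begin{equation}\label{count}
r_j\leq\binom{r_1+j-1}{j}.
\end{equation}
We let $\ell_0$ be the evaluation map, and write $\|\ell_j\|$ for the operator norm of $\ell_j$ on $F^j_x$.

Let $\sigma$ be a local holomorphic section of $F^{j+1}$. Regard it as a $V$-valued function, and let $\sigma_\xi\in V$ be its derivative along $\xi\in T'M$. On $U_j$ define
$$\mathrm{II}_\xi:F^{j+1}\to V/F^{j+1},\quad\sigma\mapsto[\sigma_\xi],\qquad\ve_j=\sum_i\|\mathrm{II}_{e_i}\|^2_{HS}.$$
Thus $\ve_j$ is the energy density of the osculating map $x\mapsto F^{j+1}_x$.

\begin{lemma}\label{step}
On $U_{j+1}$ we have $\|\ell_{j+1}\|^2\leq\ve_j\|\ell_j\|^2$. Moreover there is a least $k$ with $D_k=D$, and $r_j\geq1$ for all $j\leq k$.
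\end{lemma}
\begin{proof}
The $z$-derivatives of order at most $j$ of the element $\sigma(x)\in V$ vanish at the point $x$. Differentiating these identities with respect to $x$, we find that $\sigma_\xi\in F^j$ and
$$\ell_{j+1}(\sigma)(\xi,\cdot)=-\ell_j(\sigma_\xi).$$
Since $\ell_j$ vanishes on $F^{j+1}$, the inequality follows.

If $r_j=0$, then $F^j=F^{j+1}$ on $U_j$, so $\sigma_\xi\in F^{j+1}$ and this subbundle is locally constant. Its elements then vanish on an open set, so it is zero. Hence the $D_j$ increase strictly until they reach $D$.
\end{proof}

We now define the Wronskians. For $j\leq k$ and $s_1,\dots,s_{D_j}\in V$, let
$$\Phi_j(s_1,\dots,s_{D_j})=\sum\pm\bigotimes_{i=0}^j\ \bigwedge_{a\in I_i}(\nabla')^is_a.$$
The sum is over the partitions of $\{1,\dots,D_j\}$ into sets $I_0,\dots,I_j$ with $|I_i|=r_i$, and the sign is that of the corresponding shuffle. This is an alternating form on $V$ with values in a tensor bundle twisted by $L^{D_j}$, and it is smooth on all of $M$. Let $W_j$ be the square of its norm.

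\begin{lemma}\label{wronski}
For $j\leq k$ we have $\{W_j>0\}=U_j$, and this set has full measure. The function $\log W_j$ is almost subharmonic, with
\begin{equation}\label{plucker}
\Delta\log W_j\geq\ve_j-D_je_L.
\end{equation}
On $U_j$ we also have
\begin{equation}\label{upper}
W_j\leq\|\ell_0\|^{2D_j}\prod_{i<j}\ve_i^{D_j-D_i}.
\end{equation}
\end{lemma}
\begin{proof}
Suppose that $x\notin U_j$, and let $i\leq j$ be the first index with $x\notin U_i$. The first $i+1$ factors of $\Phi_j$ are alternating in $D_i$ arguments, and they factor through $V/F^{i+1}_x$. This space has dimension less than $D_i$, so $W_j(x)=0$.

Now let $x\in U_j$. Then $\Phi_j$ vanishes if one of its arguments lies in $F^{j+1}_x$. Choose $\sigma_1,\dots,\sigma_{D_j}\in V$ consisting of lifts of bases of the spaces $F^i_x/F^{i+1}_x$, $0\leq i\leq j$. On these arguments only one partition contributes, and
\begin{equation}\label{triang}
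\Phi_j(\sigma_1,\dots,\sigma_{D_j})=\pm\bigotimes_{i=0}^j\ \bigwedge_{a\in I_i}\ell_i(\sigma_a)\neq0,
\end{equation}
where $I_i$ indexes the basis of $F^i_x/F^{i+1}_x$. Taking the $\sigma_a$ orthonormal and orthogonal to $F^{j+1}_x$, we get $0<W_j\leq\prod_{i\leq j}\|\ell_i\|^{2r_i}$. Together with Lemma \ref{step} this proves \eqref{upper}.

Next let $j\geq1$, and choose the $\sigma_a$ to depend holomorphically on $z$. By \eqref{lead} and \eqref{triang}, locally
$$\Phi_j=\alpha\otimes\tau\otimes t^{D_j},$$
where $\tau$ is a holomorphic tensor and $\alpha$ is a nonvanishing holomorphic map to $\Lambda^{D_j}V^*$ that gives the Pl\"ucker coordinates of $F^{j+1}$. The same holds for $j=0$, with $\tau=1$ and $\alpha(s)=s/t$. By \eqref{chain} and the formula for the Fubini--Study metric of a Grassmannian, $\Delta\log|\alpha|^2=\ve_j$. Lemma \ref{bochner} now gives \eqref{plucker} on $U_j$, and Lemma \ref{extend} gives the remaining assertions.
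\end{proof}

On the dense open set $U_k$ the total order of $V$ is constant. We denote it by
$$\ord V=\sum_jjr_j=\sum_{i<k}(D-D_i).$$
By \eqref{count},
\begin{equation}\label{lower}
\ord V\geq\sigma_m(D)\qquad\text{for every }m\geq\max(r_1,1).
\end{equation}
The next proposition is the Schwarz Lemma on a ball.

\begin{prop}\label{schwarz}
Let $o\in U_k$ and $R\geq1+2\rho(o)$. Suppose that the inner product of $V$ is such that $\|\ell_0\|\leq1$ on $B_R$, and put $A=\max_j|\log W_j(o)|$. Then
$$2\ord V\cdot\log R\leq-\log W_k(o)+D\,T_L(R)+C\log\big(2+A+T_L(R)\big),$$
where $C$ depends only on $D$ and $C_0$.
\end{prop}
\begin{proof}
Write $T=T_L(R)$, $\Lambda=2+A+T$ and
$$X_j=\int\log W_j\,d\mu,\qquad Y_j=\int\log\ve_j\,d\mu.$$
By \eqref{plucker} and Lemma \ref{mean}(i),
\begin{equation}\label{first}
0\leq\int G\ve_j\,dV\leq X_j-\log W_j(o)+DT.
\end{equation}
By \eqref{upper},
\begin{equation}\label{second}
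X_j\leq\sum_{i<j}(D_j-D_i)Y_i.
\end{equation}
We claim that for all $j<k$,
\begin{equation}\label{claim}
Y_j\leq-2\log R+C\log\Lambda.
\end{equation}
Suppose that this holds for all $i<j$, which is vacuous if $j=0$. Since $R\geq1$, \eqref{second} gives $X_j\leq C\log\Lambda$. Then \eqref{first} gives $\int G\ve_j\,dV\leq C\Lambda$, and \eqref{claim} follows from Lemma \ref{mean}(ii).

Finally, \eqref{first} and \eqref{second} with $j=k$ give
$$\log W_k(o)-DT\leq X_k\leq-2\ord V\cdot\log R+C\log\Lambda.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Here $L$ is trivial, so $T_L=0$. The lower bound is \eqref{lower} with $m=n$.

For the upper bound choose $d_a>\deg s_a$. There is a constant $b$ such that
$$\sum_a\Big|\frac{s_a}{bR^{d_a}}\Big|^2\leq1\quad\text{on }B_R,\text{ for all }R\geq1.$$
Give $V$ the inner product in which the functions $s_a/(bR^{d_a})$ are orthonormal, and fix $o\in U_k$. The sets $U_j$ and the forms $\Phi_j$ do not depend on the inner product. Hence $A=O(\log R)$ as $R\to\infty$. Since $\Phi_k$ is a form of top degree on $V$,
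$$\log W_k(o)=-2\Big(\sum_ad_a\Big)\log R+\mathrm{const}.$$
So Proposition \ref{schwarz} gives
$$2\ord V\cdot\log R\leq2\Big(\sum_ad_a\Big)\log R+O(\log\log R).$$
We let $R\to\infty$, and then $d_a\to\deg s_a$.
\end{proof}

\section{Holomorphic functions of polynomial growth}
In this section we prove Theorem \ref{main2} and Corollary \ref{cor1}.\\

Let $m\leq n$ be as in Corollary \ref{cor1}. If $m=0$ there is nothing to prove, so assume that $m\geq1$. Every finite-dimensional $V\subset\cO_P(M)$ has $r_1\leq m$. By Theorem \ref{main1} and \eqref{lower}, any $D$ linearly independent functions in $\cO_P(M)$ satisfy
\begin{equation}\label{avg}
\frac{\sigma_m(D)}{D}\leq\frac1D\sum_a\deg s_a.
\end{equation}
The left side is strictly increasing in $D$, and it equals $km/(m+1)$ when $D=\binom{m+k}{m}$. In particular
\begin{equation}\label{asym}
\frac{\sigma_m(D)}{D}\sim\frac{m}{m+1}(m!\,D)^{1/m}\qquad\text{as }D\to\infty.
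\end{equation}

\begin{proof}[Proof of Theorem \ref{main2}]
Put $N(d)=\dim\cO_d(M)$. By \eqref{avg}, $N(d)\leq\binom{m+k}{m}$ whenever the integer $k$ satisfies $km/(m+1)\geq d$. The same argument with $\sigma_n$ in place of $\sigma_m$ gives the first assertion. If $m<n$, then $N(d)=O(d^m)$ and the limit is $0$.

Let $m=n$. We first show that $N(d)/d^n$ converges, by the standard argument of Okounkov. Choose $n$ functions in $\cO_P(M)$ that form holomorphic coordinates centered at some point. Let $\nu(s)\in\mathbb{N}^n$ be the lexicographically least exponent in the Taylor series of $s$, and let
$$\Gamma=\{(\nu(s),d):d\in\mathbb{N},\ 0\neq s\in\cO_d(M)\}.$$
This is a semigroup that generates $\mathbb{Z}^{n+1}$. It has exactly $N(d)$ elements at level $d$, and only the origin at level $0$. Let $K$ be the closed convex hull of the points $\nu/d$, for $(\nu,d)\in\Gamma$ with $d\geq1$.

For any semigroup in $\mathbb{N}^{n+1}$ that generates $\mathbb{Z}^{n+1}$, has only the origin at level $0$, and has bounded $K$, the number of elements at level $d$ is asymptotic to $\mathrm{vol}(K)d^n$ (\cite{LM}, Proposition 2.1). Apply this first to the finitely generated subsemigroups of $\Gamma$ that generate $\mathbb{Z}^{n+1}$. Since $N(d)=O(d^n)$, we see that our $K$ has finite volume. It is convex with nonempty interior, so it is bounded. Hence the result applies to $\Gamma$ itself, and $N(d)\sim cd^n/n!$ for some $c>0$.

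Now take a basis of $\cO_d(M)$ adapted to the filtration by degree. Its mean degree is
$$d-\frac{1}{N(d)}\int_0^dN(t)\,dt\sim\frac{n}{n+1}\,d.$$
By \eqref{avg} and \eqref{asym} we get $c^{1/n}\leq1$, as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
The functions $f_i$ are algebraically independent. Their degrees $d_i$ are at least $1$, by \eqref{avg} applied to $\{1,f_i\}$.

Suppose that $l$ elements of the field of fractions are linearly independent over $\C(f_1,\dots,f_m)$. After clearing denominators we may assume that they are functions $h_1,\dots,h_l\in\cO_P(M)$. Then the functions $f^\alpha h_j$ with $\sum_i\alpha_id_i\leq t$ are linearly independent over $\C$. As $t\to\infty$ their number is asymptotic to $lt^m/(m!\prod_id_i)$, and their mean degree is at most $(1+o(1))\,tm/(m+1)$. By \eqref{avg} and \eqref{asym}, $l\leq\prod_id_i$.
\end{proof}

\section{Targets with negative holomorphic sectional curvature}
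In this section we prove Theorem \ref{main3}. We first show that $f$ has the growth of a rational map. Proposition \ref{schwarz} then makes its image algebraic, and we conclude as in Carlson--Griffiths \cite{CG}.\\

The first step is an integral estimate. It averages over tangent directions, as in Royden \cite{Ro}, and then integrates by parts. For related work on Hermitian metrics on compact K\"ahler manifolds, see Tang \cite{Ta} and Wan \cite{Wa}.

\begin{lemma}\label{energy}
Let $(M,g)$ be a complete K\"ahler manifold with nonnegative Ricci curvature, and let $(N,h)$ be a Hermitian manifold with holomorphic sectional curvature at most $-\kappa<0$. If $f:M\to N$ is holomorphic and $e=\mathrm{tr}_gf^*h$, then on every geodesic ball $B$ of radius $r$,
$$\frac{1}{\mathrm{Vol}(B)}\int_Be^2\,dV\leq\frac{C(n)}{\kappa^2r^4}.$$
\end{lemma}
\begin{proof}
Put $a=f^*h$. If $\gamma$ is a holomorphic disc in $M$, then $E=|(f\circ\gamma)'|^2_h$ satisfies $E_{\zeta\ov{\zeta}}\geq\kappa E^2$. Apply this to $\gamma(\zeta)=\zeta v+\zeta^2w/2$ in K\"ahler normal coordinates. At the center we have
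$$\nabla_{\ov{l}}\nabla_ia_{k\ov{j}}=\del_{\ov{l}}\del_ia_{k\ov{j}}+R_{i\ov{l}k\ov{p}}\,a_{p\ov{j}}.$$
Therefore, for all $v$ and $w$,
\begin{multline}\label{disc}
(\nabla_{\ov{v}}\nabla_va)(v,\ov{v})+2\,\mathrm{Re}\,(\nabla_va)(v,\ov{w})+a(w,\ov{w})\\
\geq\kappa\,a(v,\ov{v})^2+R_{i\ov{l}k\ov{p}}\,a_{p\ov{j}}\,v^iv^k\ov{v^l}\,\ov{v^j}.
\end{multline}
Let $\chi\geq0$ be a compactly supported Lipschitz function, and put $\varphi=\chi^4$. On $\{\chi>0\}$ let $\xi=\del\log\varphi$. We take $w=\frac12\xi(v)v$, and average \eqref{disc} over a standard complex Gaussian vector $v$. The mean of $v^iv^k\ov{v^l}\,\ov{v^j}$ is $\delta_{il}\delta_{kj}+\delta_{ij}\delta_{kl}$. Writing $b_l=\nabla_le+\sum_i\nabla_ia_{l\ov{i}}$, we obtain
$$\sum_l\nabla_{\ov{l}}b_l+\mathrm{Re}\sum_l\ov{\xi_l}\,b_l+\frac12|\xi|^2e\geq\kappa e^2+2\langle\mathrm{Ric},a\rangle\geq\kappa e^2.$$
After we multiply by $\varphi$ and integrate, the first two terms cancel. Hence
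$$\kappa\int\chi^4e^2\,dV\leq8\int\chi^2|\del\chi|^2e\,dV,\qquad\text{and so}\qquad\kappa^2\int\chi^4e^2\,dV\leq64\int|\del\chi|^4\,dV.$$
The lemma follows by choosing the usual cutoff function and using volume doubling.
\end{proof}

The second step holds in the generality of Section 4.

\begin{prop}\label{algebraic}
Let $M$ satisfy \eqref{hyp}, let $f$ be a holomorphic map from $M$ to a projective space, of maximal rank $m\geq1$, and let $L=f^*\cO(1)$. Suppose that there is a constant $\delta$ such that, for every base point $o$, $T_L(R)\leq\delta\log R+O(1)$ as $R\to\infty$. Then the Zariski closure $Y$ of $f(M)$ is an irreducible variety of dimension $m$.
\end{prop}
\begin{proof}
The variety $Y$ is irreducible because nonzero sections vanish only on sets of measure zero. Clearly $\dim Y\geq m$.

Let $V$ be the space of sections of $L^p$ obtained by pulling back the forms of degree $p$. It has $r_1=m$, and its dimension $D$ grows like $p^{\dim Y}$. Choose an inner product on $V$, independent of $R$, with $\|\ell_0\|\leq1$ on $M$. Letting $R\to\infty$ in Proposition \ref{schwarz}, we get $2\ord V\leq Dp\delta$. By \eqref{lower} and \eqref{asym}, $D=O(p^m)$. Hence $\dim Y\leq m$.
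\end{proof}

We will use the following result of Qin and Tian (\cite{QT}, Section 1): \emph{a compact complex manifold that admits no nonconstant holomorphic map from $\C$ is projective, and each of its irreducible subvarieties of positive dimension is of general type.} Projectivity was proved for K\"ahler manifolds in \cite{OAI}, and in general also in \cite{LSWZ}.

\begin{proof}[Proof of Theorem \ref{main3}]
Suppose that $f$ has maximal rank $m\geq1$. By the Ahlfors--Schwarz Lemma there is no nonconstant holomorphic map from $\C$ to $N$. So we may embed $N$ in a projective space, and we put $L=f^*\cO(1)$.

Since $N$ is compact, $e_L$ is comparable to $\mathrm{tr}_gf^*h$. By Lemma \ref{energy}, the mean of $e_L$ on any ball of radius $r$ is at most $C/r^2$. The heat kernel $p_t$ of $\Delta$ satisfies the Li--Yau bound \cite{LY}
$$p_t(o,x)\leq\frac{C}{\mathrm{Vol}\,B(o,\sqrt t)}\,e^{-d(o,x)^2/Ct}.$$
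Summing over dyadic annuli and using volume doubling, we find that $\int p_t(o,\cdot)e_L\,dV$ is at most $C/t$, with $C$ independent of $o$, and that it is bounded for $t\leq1$. By Lemma \ref{mean}(iii),
$$T_L(R)\leq\int_0^\infty e^{-t/R^2}\int p_t(o,\cdot)e_L\,dV\,dt\leq C\log R+O(1).$$
By Proposition \ref{algebraic}, the Zariski closure $Y\subset N$ of $f(M)$ has dimension $m$. It is of general type.

Let $\pi:\ti{Y}\to Y$ be a projective resolution. By Kodaira's lemma, for some $p\geq1$ there is a nonzero section $s$ of $K_{\ti{Y}}^{p}\otimes\pi^*\cO(-1)$. The map $\ti{f}=\pi^{-1}\circ f$ is meromorphic of rank $m$, and it is holomorphic outside an analytic set of codimension at least two. Hence $\ti{f}^*s$ extends to a nonzero holomorphic section of $(\Lambda^mT^*M)^{\otimes p}\otimes L^{-1}$. By Lemmas \ref{bochner} and \ref{extend}, the function $u=\log|\ti{f}^*s|^2$ is almost subharmonic, and
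$$\Delta u\geq e_L,\qquad u\leq C+pm\log\ti{e}\quad\text{almost everywhere}.$$
Here $\ti{e}$ is the energy density of $\ti{f}$, for a fixed projective embedding of $\ti{Y}$.

The birational map $\pi^{-1}$ is given by forms $P_0,\dots,P_b$ of some degree $l$. The function $v=\log\sum_j|P_j\circ f|^2$, with norms taken in $L^l$, is bounded above and satisfies $\Delta v\geq\ti{e}-le_L$. Choose the base point $o$ so that $u(o)$ and $v(o)$ are finite, and write $T=T_L(R)$. Lemma \ref{mean}(i) applied to $v$ gives $\int G\ti{e}\,dV\leq C+lT$. Then Lemma \ref{mean}(i) applied to $u$, followed by Lemma \ref{mean}(ii), gives
$$u(o)+T\leq\int u\,d\mu\leq C+pm\log(C+lT)-2pm\log R.$$
But $T-pm\log(C+lT)$ is bounded below for $T\geq0$. Letting $R\to\infty$ we reach a contradiction.
\end{proof}

\begin{thebibliography}{CFYZ}
\bibitem[Ah]{Ah} L.V. Ahlfors, \emph{The theory of meromorphic curves}, Acta Soc. Sci. Fennicae (N.S. A) \textbf{3} (1941), no. 4.
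\bibitem[At]{At} A. Atsuji, \emph{A second main theorem of Nevanlinna theory for meromorphic functions on complete K\"ahler manifolds}, J. Math. Soc. Japan \textbf{60} (2008), 471--493.
\bibitem[BS]{BS} K. Broder, J. Stanfield, \emph{A general Schwarz lemma for Hermitian manifolds}, arXiv:2309.04636.
\bibitem[CG]{CG} J. Carlson, P. Griffiths, \emph{A defect relation for equidimensional holomorphic mappings between algebraic varieties}, Ann. of Math. \textbf{95} (1972), 557--584.
\bibitem[Ca]{Ca} T.K. Carne, \emph{Brownian motion and Nevanlinna theory}, Proc. London Math. Soc. \textbf{52} (1986), 349--368.
\bibitem[CFYZ]{CFYZ} B.-L. Chen, X.-Y. Fu, L. Yin, X.-P. Zhu, \emph{Sharp dimension estimates of holomorphic functions and rigidity}, Trans. Amer. Math. Soc. \textbf{358} (2006), 1435--1454.
\bibitem[CY]{CY} S.-Y. Cheng, S.-T. Yau, \emph{Differential equations on Riemannian manifolds and their geometric applications}, Comm. Pure Appl. Math. \textbf{28} (1975), 333--354.
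\bibitem[CM]{CM} T.H. Colding, W.P. Minicozzi II, \emph{Weyl type bounds for harmonic functions}, Invent. Math. \textbf{131} (1998), 257--298.
\bibitem[LM]{LM} R. Lazarsfeld, M. Musta\c{t}\u{a}, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 783--835.
\bibitem[Li1]{Li1} P. Li, \emph{Harmonic functions of linear growth on K\"ahler manifolds with nonnegative Ricci curvature}, Math. Res. Lett. \textbf{2} (1995), 79--94.
\bibitem[Li2]{Li2} P. Li, \emph{Harmonic sections of polynomial growth}, Math. Res. Lett. \textbf{4} (1997), 35--44.
\bibitem[LY]{LY} P. Li, S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. \textbf{156} (1986), 153--201.
\bibitem[LSWZ]{LSWZ} Y. Li, H. Sun, Z. Wang, X. Zhou, \emph{Disc functionals and rational curves}, arXiv:2611.30833.
\bibitem[Liu]{Liu} G. Liu, \emph{Three-circle theorem and dimension estimate for holomorphic functions on K\"ahler manifolds}, Duke Math. J. \textbf{165} (2016), 2899--2919.
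\bibitem[Mo]{Mo} N. Mok, \emph{An embedding theorem of complete K\"ahler manifolds of positive holomorphic bisectional curvature onto affine algebraic varieties}, Bull. Soc. Math. France \textbf{112} (1984).
\bibitem[Ni]{Ni} L. Ni, \emph{A monotonicity formula on complete K\"ahler manifolds with nonnegative bisectional curvature}, J. Amer. Math. Soc. \textbf{17} (2004), 909--946.
\bibitem[OAI]{OAI} OpenAI, \emph{Canonical ampleness of compact hyperbolic K\"ahler manifolds}, preprint, September 2026.
\bibitem[QT]{QT} X. Qin, Y. Tian, \emph{Brody hyperbolicity, canonical ampleness, and subvarieties of general type}, arXiv:2611.41453.
\bibitem[Ro]{Ro} H.L. Royden, \emph{The Ahlfors--Schwarz lemma in several complex variables}, Comment. Math. Helv. \textbf{55} (1980), 547--558.
\bibitem[St]{St} M.B. Stenzel, \emph{Ricci-flat metrics on the complexification of a compact rank one symmetric space}, Manuscripta Math. \textbf{80} (1993), 151--163.
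\bibitem[Ta]{Ta} K. Tang, \emph{Hermitian manifolds with nonpositive holomorphic sectional curvature}, arXiv:2607.23246.
\bibitem[To]{To} V. Tosatti, \emph{A general Schwarz Lemma for almost-Hermitian manifolds}, Comm. Anal. Geom. \textbf{15} (2007), 1063--1086.
\bibitem[Wa]{Wa} X. Wan, \emph{Positivity of the canonical bundle and Hermitian metrics with quasi-negative holomorphic sectional curvature}, arXiv:2610.08111.
\bibitem[YZ]{YZ} X. Yang, F. Zheng, \emph{On real bisectional curvature for Hermitian manifolds}, Trans. Amer. Math. Soc. \textbf{371} (2019), 2703--2718.
\bibitem[Ya1]{Ya1} S.-T. Yau, \emph{A general Schwarz lemma for K\"ahler manifolds}, Amer. J. Math. \textbf{100} (1978), 197--203.
\bibitem[Ya2]{Ya2} S.-T. Yau, \emph{Open problems in geometry}, Proc. Sympos. Pure Math. \textbf{54}, Part 1 (1993), 1--28.
\end{thebibliography}

\end{document}
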